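\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\title[Generic smoothness for $K$-trivial surfaces]
{Generic smoothness for $K$-trivial surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{thm}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathfrak{q}}
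\newcommand{\ok}{\overline{k}}
\newcommand{\oX}{\overline{X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\length}{length}

\begin{document}

\begin{abstract}
Let $X$ be a regular projective surface over a field $k$ of characteristic $p>0$ such that $H^0(X,\MO_X)=k$ and $K_X$ is numerically trivial. We prove that $X$ is smooth if $p\geq 23$, and that $X$ is geometrically normal, with at most one geometric singular point, if $p\geq 13$. Both bounds are optimal. This is the two-dimensional counterpart of the theorem that quasi-elliptic fibrations exist only in characteristics two and three.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fibrations whose fibres have trivial canonical divisor are among the building blocks of the classification of algebraic varieties. In positive characteristic, every fibre of such a fibration can be singular even when the total space is smooth. In other words, the generic fibre, which is a regular variety over an imperfect field, need not be smooth. In relative dimension one, Tate's theorem on genus change \cite{Tat52} confines this phenomenon to characteristics two and three, where it gives the quasi-elliptic fibrations of Bombieri--Mumford \cite{BM76}.

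It is then natural to ask in which characteristics the same phenomenon occurs in relative dimension two. For del Pezzo surfaces this is known: a regular del Pezzo surface is geometrically normal if $p\geq 5$ by Patakfalvi--Waldron \cite{PW22}, and smooth if $p\geq 11$ by Bernasconi--Tanaka \cite{BT22}. This article answers the question for surfaces with numerically trivial canonical divisor.

\begin{thm}[Theorem \ref{t-main}]\label{i-main}
Let $k$ be a field of characteristic $p\geq 13$ with algebraic closure $\ok$. Let $X$ be a regular projective surface over $k$ such that $H^0(X,\MO_X)=k$ and $K_X\equiv 0$. Then one of the following holds.
\begin{enumerate}
\item $X$ is smooth over $k$.
\item $p\in\{13,17,19\}$, and $X\times_k\ok$ is a normal surface with exactly one singular point. This point is of type $A_{p-1}$, and the minimal resolution of $X\times_k\ok$ is a K3 surface.
\end{enumerate}
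In particular, $X$ is geometrically normal, and $X$ is smooth if $p\geq 23$.
\end{thm}

Neither of the numbers $13$ and $23$ can be replaced by a smaller prime.

\begin{thm}[Section \ref{s-ex}]\label{i-ex}
Set $k:=\F_p(t)$. In each of the following cases, there is a regular projective surface $X$ over $k$ with $H^0(X,\MO_X)=k$ and $K_X\sim 0$ which has the stated property.
\begin{enumerate}
\item $p$ is any prime with $p\leq 19$, and $X$ is not smooth.
\item $p=11$, and $X$ is geometrically integral but not geometrically normal.
\end{enumerate}
\end{thm}

In terms of fibrations, Theorem \ref{i-main} reads as follows. It applies, for instance, to the Iitaka fibration of a good minimal model of dimension $n$ and Kodaira dimension $n-2$.

\begin{cor}[Corollary \ref{c-fib}]\label{i-fib}
Let $f:\mathcal X\to B$ be a projective morphism of normal varieties over an algebraically closed field of characteristic $p>0$. Assume that $f_*\MO_{\mathcal X}=\MO_B$, $\dim\mathcal X=\dim B+2$, and $K_{\mathcal X}$ is numerically trivial on the generic fibre.
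\begin{enumerate}
\item If $\mathcal X$ is canonical and $p\geq 13$, then a general fibre of $f$ is a normal surface with at worst rational double points.
\item If $\mathcal X$ is terminal and $p\geq 23$, then a general fibre of $f$ is smooth.
\end{enumerate}
\end{cor}

The closest earlier work is that of Wang--Zhang \cite{WZ}, who study the geometric singularities of regular surfaces with nef anti-canonical divisor and construct geometrically non-normal $K$-trivial surfaces in characteristic at most seven (see also \cite{CWZ}). We claim no novelty for geometric reducedness (Proposition \ref{p-reduced}), which is proved here to keep the argument self-contained. The rational double points that occur on geometric generic fibres were studied by Hirokado \cite{Hir04} and determined by Schr\"oer \cite{Sch08}. Given his result, the number $23$ is easy to obtain once only rational double points are known to occur. The main task is therefore to exclude everything else.

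\subsection{Overview of the proofs and contents}

Set $\oX:=X\times_k\ok$. Let $Y$ be the normalisation of $\oX_{\rm red}$ and let $Z$ be the minimal resolution of $Y$. By \cite{PW22}, which refines \cite{Tan18}, we have $-K_Y\equiv(p-1)C$ for an effective Weil divisor $C$. This does not bound $p$ directly, because $Y$ can have singular points whose indices grow with $p$. We have to rule out the following three cases.
\begin{enumerate}
\item[(I)] $\oX$ is not reduced.
\item[(II)] $\oX$ is reduced but not normal.
\item[(III)] $\oX$ is normal but not canonical.
\end{enumerate}

\subsubsection{Rulings}

In each case $Z$ is a rational surface with an effective anti-canonical divisor. Let $F_Y\subset Y$ be the image of a general fibre of a ruling on $Z$. In Section \ref{s-ruling} we prove
\[
F_Y^2\geq 1-\frac 3p
\]
by blowing up a point of the regular surface $X$ and applying the adjunction formula over $k$. This lower bound is independent of the singularities of $Y$, and it excludes (I).

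\subsubsection{Non-smooth curves}

Section \ref{s-nonnormal} treats (II). The inequality above and the Hodge index theorem show that the curves along which $X$ is not smooth form a negative semi-definite configuration. If it is not definite, then we compare it with Kodaira's list of singular fibres. The largest multiplicity in that list is six, and this leads to $p\leq 12$. If it is definite, then the constant field of its fundamental cycle gives too many functions on the anti-canonical divisor of $Z$.

\subsubsection{Isolated singularities}

Section \ref{s-normal} treats (III). Every local $2$-form vanishing at a singular point of $\oX$ extends to $Z$. For $p\geq 13$, an argument of Brian\c{c}on--Skoda type shows that such a point is of type $A_{q-1}$ for a power $q$ of $p$. Section \ref{s-ex} contains the examples.

\section{Preliminaries}

\subsection{Notation}

We adopt the following conventions.
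\begin{enumerate}
\item A {\em variety} over a field $k$ is an integral separated scheme of finite type over $k$. Its function field is denoted by $K(-)$. {\em Curves} and {\em surfaces} are varieties of dimension one and two.
\item Degrees, intersection numbers, and $h^i$ are computed over the base field. Thus the degree of an invertible sheaf on a projective curve $\Gamma$ is divisible by $h^0(\Gamma,\MO_\Gamma)$.
\item Linear and numerical equivalence are denoted by $\sim$ and $\equiv$.
\item A scheme over $\ok$ is a {\em canonical surface} if it is a normal surface with at worst rational double points.
\item A {\em ruling} on a smooth projective surface over $\ok$ is a morphism onto a smooth curve whose general fibre is isomorphic to $\P^1$.
\end{enumerate}

\begin{dfn}
A {\em regular $K$-trivial surface} over a field $k$ is a regular projective surface $X$ over $k$ such that $H^0(X,\MO_X)=k$ and $K_X\equiv 0$.
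\end{dfn}

\begin{rem}\label{r-reduction}
A regular $K$-trivial surface descends to one over a finitely generated subfield of $k$, since regularity descends along faithfully flat morphisms. It also remains a regular $K$-trivial surface over the separable closure of its base field. Neither operation affects the conclusion of Theorem \ref{i-main}. Hence it is enough to work in the following setting.
\end{rem}

\begin{nota}\label{n-main}
Let $k$ be the separable closure of a finitely generated field of characteristic $p>0$. Note that $k$ is infinite and $[k:k^p]<\infty$. Let $X$ be a regular $K$-trivial surface over $k$.
\begin{enumerate}
\item Set $\oX:=X\times_k\ok$, which is an irreducible Gorenstein scheme. Let $\varepsilon$ be the length of its local ring at the generic point.
\item Let $Y$ be the normalisation of $\oX_{\rm red}$, let $\pi:Y\to X$ be the induced morphism, and let $\rho:Z\to Y$ be the minimal resolution.
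\item For a divisor $A$ on $X$, set $A_Y:=\pi^*A$ and $A_Z:=\rho^*A_Y$. We have $A\cdot A'=\varepsilon\,A_Y\cdot A'_Y$ for divisors $A$ and $A'$ on $X$.
\item If $\oX$ is reduced, then $L$ denotes the sum of the prime divisors at whose generic points $X$ is not smooth over $k$. By Serre's criterion, $\oX$ is normal if and only if $L=0$.
\end{enumerate}
\end{nota}

\subsection{Purely inseparable base changes}

\begin{lem}\label{l-basic}
We use Notation \ref{n-main}. Then the following hold.
\begin{enumerate}
\item $\pi$ is a homeomorphism. If $\Gamma$ is a prime divisor on $X$, then $\Gamma_Y$ is a prime divisor multiplied by $p^e$ for some $e\geq 0$. In particular, $Y$ is $\Q$-factorial.
\item Every $\rho$-exceptional curve is rational.
\end{enumerate}
\end{lem}

\begin{proof}
The surface $Y$ is the normalisation of $X$ in the purely inseparable extension $K(Y)=\ok\cdot K(X)$ of $K(X)$, which gives (1). Let $E$ be a $\rho$-exceptional curve. Its valuation restricts to a divisorial valuation of $K(X)$ centred at a closed point. As $X$ is regular, this valuation is extracted by a sequence of blowups at closed points \cite[Theorem 8.3.26]{Liu02}. Its residue field is thus $k'(u)$ for a finite extension $k'$ of $k$. Hence $K(E)$ is purely inseparable over $\ok(u)$, and (2) follows.
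\end{proof}

\begin{thm}[{\cite[Theorems 1.1 and 1.2]{PW22}}]\label{t-PW}
Let $k$ be as in Notation \ref{n-main}, and let $V$ be a normal projective variety over $k$ with $H^0(V,\MO_V)=k$. Let $W$ be the normalisation of $(V\times_k\ok)_{\rm red}$ and let $\phi:W\to V$ be the induced morphism. Then
\[
K_W+(p-1)C\sim\phi^*K_V
\]
for an effective Weil divisor $C$. If $V\times_k\ok$ is reduced, then $(p-1)C$ can be taken to be the conductor of $W\to V\times_k\ok$.
\end{thm}

\begin{nota}\label{n-D}
We use Notation \ref{n-main}. Fix an effective Weil divisor $C$ on $Y$ with $K_Y+(p-1)C\sim\pi^*K_X$. If $\oX$ is reduced, then we take $(p-1)C$ to be the conductor, so that $\Supp C=\Supp L_Y$. Define $D$ by
\[
K_Z+D=\rho^*(K_Y+(p-1)C).
\]
It has integral coefficients, because $K_Y+(p-1)C$ is Cartier. Since $\rho$ is the minimal resolution, we have
\[
D\geq(p-1)\rho^*C,\qquad \rho_*D=(p-1)C,\qquad D\equiv-K_Z.
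\]
\end{nota}

We shall need to compare $C$ with a Cartier divisor coming from $X$. The method of the next lemma is that of \cite{PW22}, and the moving part in (2) was found by Ji--Waldron \cite{JW21}.

\begin{lem}\label{l-jac}
We use Notation \ref{n-D}. Then there are effective divisors $J$ on $X$ and $N$ on $Y$ such that
\[
(p-1)C\equiv\frac{p-1}{p}J_Y+N
\]
and the following hold.
\begin{enumerate}
\item If $\oX$ is reduced, then $\Supp J=\Supp L$ and $\Supp N\subset\Supp L_Y$.
\item If $\oX$ is not reduced, then $J_Y\geq pP$, where $P$ is the polar divisor of a non-constant rational function on $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $K:=K(X)$, and write $\Omega_X,\Omega_k,\Omega_K$ for the modules of differentials over $\F_p$. The sheaf $\Omega_X$ is locally free, with determinant $\MO_X(K_X)$. Define $\mathcal K$ by the exact sequence
\[
0\to\mathcal K\to\Omega_k\otimes_k\MO_X\to\Omega_X\to\Omega_{X/k}\to 0.
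\]
Then $\mathcal K=0$ if and only if $\oX$ is reduced. Fix a basis of $\Omega_k$. The Pl\"ucker coordinates of $\mathcal K$ are sections of $(\det\mathcal K)^{-1}$. Let $M$ be the divisor of a nonzero one, where $M:=0$ if $\mathcal K=0$. Let $T$ be the effective divisor given by the lengths of the torsion subsheaf of $\Omega_{X/k}$ at the points of codimension one. Set $J:=M+T$. For $\mathcal F:=(\Omega_{X/k})^\vee$, the exact sequence gives
\[
c_1(\mathcal F)\sim-K_X+J.
\]

The sheaf $\mathcal F$ is a foliation with field of constants $kK^p$. Let $\beta:X\to X/\mathcal F$ be the quotient. The canonical bundle formula for a foliation (\cite{Eke87}, see also \cite{PW22}) states that $K_X\sim\beta^*K_{X/\mathcal F}+(p-1)c_1(\mathcal F)$. Hence
\[
\beta^*K_{X/\mathcal F}\sim pK_X-(p-1)J.
\]
Let $\pi_1:X_1\to X$ be the normalisation of $X$ in $k^{1/p}K$. Taking $p$-th powers identifies $X_1$ with $X/\mathcal F$ as a scheme, and then $\beta\circ\pi_1$ becomes the absolute Frobenius morphism. Therefore
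\[
-K_{X_1}\equiv\frac{p-1}{p}\pi_1^*J.
\]
By Theorem \ref{t-PW}, applied to $X_1$ over the field $H^0(X_1,\MO_{X_1})$, the pullback of $K_{X_1}$ to $Y$ is linearly equivalent to $K_Y+N$ for an effective divisor $N$. Since $-K_Y\equiv(p-1)C$, we get the required equivalence.

Let us show (1). If $\oX$ is reduced, then $J=T$ and $\Omega_{X/k}$ has rank two, so that $\Supp J=\Supp L$. Moreover, $X_1$ is the normalisation of $X\times_kk^{1/p}$ and we may take $N$ to be the conductor of $Y\to X_1\times_{k^{1/p}}\ok$. This is supported on $L_Y$. Thus (1) holds.

Let us show (2). The map $\Omega_{kK^p/K^p}\otimes_{kK^p}K\to\Omega_K$ is injective, because a $p$-basis of $kK^p$ over $K^p$ extends to one of $K$. Hence the generic stalk $\mathcal K_K$ of $\mathcal K$ is obtained by scalar extension from the kernel of $\Omega_k\otimes_kkK^p\to\Omega_{kK^p/K^p}$. In particular, the ratios of the Pl\"ucker coordinates lie in $kK^p$.

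Suppose that they all lie in $k$. Then $\mathcal K_K=V\otimes_kK$ for a nonzero subspace $V\subset\Omega_k$. The annihilator of $V$ in $\Der(k)$ consists of the derivations of $k$ that extend to $K$, and so it is closed under brackets and $p$-th powers. By Jacobson's correspondence, it equals $\Der(k/k_1)$ for a field $k_1$ with $k^p\subsetneq k_1\subset k$. For $t\in k_1\setminus k^p$ we have $dt\in V$, and hence $t\in K^p$. This is impossible, as $k$ is algebraically closed in $K$.

Thus there is $\varphi\in kK^p\setminus k$ whose polar divisor is at most $M$. We can write $\varphi=\psi^p$ with $\psi\in K(Y)$ non-constant, and the polar divisor $P$ of $\psi$ satisfies $pP\leq M_Y\leq J_Y$. Thus (2) holds.
\end{proof}

\section{Rulings on the minimal resolution}\label{s-ruling}

\subsection{The anti-canonical divisor}

\begin{prop}\label{p-rational}
We use Notation \ref{n-D}. Assume that $p\geq 5$ and $\oX$ is not a canonical surface. Then the following hold.
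\begin{enumerate}
\item $Z$ has a ruling. For every ruling on $Z$, some $\rho$-exceptional curve dominates the base.
\item $Z$ is rational and $D\in|-K_Z|$.
\item $H^0(D,\MO_D)=\ok$.
\item If $D=D_1+D_2$ for nonzero effective divisors $D_1$ and $D_2$, then $D_1\cdot D_2\geq 2$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\oX$ is not normal, then $C\neq 0$ by Lemma \ref{l-jac}. If $\oX$ is normal, then $\rho$ is not crepant. In either case $D\neq 0$, and hence $\kappa(Z)=-\infty$. If $Z$ were $\P^2$, then we would have $Y=Z$ and $(p-1)\deg C=3$, which is absurd. Thus $Z$ has a ruling.

A general fibre $F$ of any ruling satisfies $D\cdot F=2$. A component of $D$ that is not $\rho$-exceptional has coefficient at least $p-1>2$, and so it is disjoint from $F$. Hence $F$ meets a $\rho$-exceptional curve. Thus (1) holds. By Lemma \ref{l-basic}(2), the base of the ruling is $\P^1$. Then $Z$ is rational, and $K_Z+D\equiv 0$ implies $K_Z+D\sim 0$. Thus (2) holds.

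The assertion (3) follows from $H^0(Z,K_Z)=H^1(Z,K_Z)=0$. As for (4), we have $H^1(Z,\MO_Z)=0$ and $h^2(Z,-D_1)=h^0(Z,-D_2)=0$. Hence $H^1(D_1,\MO_{D_1})=0$, and
\[
D_1\cdot D_2=-D_1\cdot(K_Z+D_1)=2\chi(D_1,\MO_{D_1})\geq 2.\qedhere
\]
\end{proof}

\subsection{Self-intersection numbers of fibres}

The following inequality is the main tool of this article. We shall combine it with the Hodge index theorem, much as Ein--Lazarsfeld \cite{EL93} use their bound on self-intersection numbers of moving curves.

\begin{prop}\label{p-F2}
We use Notation \ref{n-D}. Assume that $p\geq 5$ and $\oX$ is not a canonical surface. Let $F$ be a general fibre of a ruling on $Z$ and set $F_Y:=\rho_*F$. Then $F_Y$ is nef and
\[
(p-1)C\cdot F_Y\leq 2,\qquad F_Y^2\geq 1-\frac3p.
\]
\end{prop}

\begin{proof}
As $F$ is nef, so is $F_Y$, and $(p-1)C\cdot F_Y=(p-1)\rho^*C\cdot F\leq D\cdot F=2$. Since $F$ meets a $\rho$-exceptional curve, we have $F_Y^2=\rho^*F_Y\cdot F>0$.

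By $K(Y)=\ok\cdot K(X)$, there are $u,v\in K(X)$ such that $(u,v)$ defines an \'etale morphism from a dense open subset of $Y$ to $\A^2_{\ok}$. The $k$-rational points are dense in $\A^2_{\ok}$. Hence we can choose a closed point $y$ of this open subset which lies on the image of a smooth fibre and satisfies $u(y),v(y)\in k$. We may assume that this fibre is $F$ and that $u(y)=v(y)=0$. For $x:=\pi(y)$, we then have $\m_x\MO_Y=\m_y$.

Let $X'\to X$ and $Y'\to Y$ be the blowups at $x$ and $y$, with exceptional divisors $E$ and $E'$. Then $Y'$ is the normalisation of $(X'\times_k\ok)_{\rm red}$, and the induced morphism $\pi':Y'\to X'$ satisfies $\pi'^*E=E'$. The proper transform $F'\subset Y'$ of $F_Y$ satisfies
\[
F'\cdot E'=1,\qquad F'^2=F_Y^2-1.
\]
Let $G$ be the prime divisor $\pi'(F')$ on $X'$. As in Lemma \ref{l-basic}, we have $\pi'^*G=mF'$, where $m=1$ or $m\geq p$.

If $m=1$, then $F'$ is Cartier. Hence $F_Y^2$ is a positive integer and we are done. Assume $m\geq p$. By $K_{X'}\equiv E$, we get
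\[
K_{X'}\cdot G=E\cdot G=\varepsilon m,\qquad G^2=\varepsilon m^2(F_Y^2-1).
\]
Since $h^0(G,\MO_G)$ divides $E\cdot G$, the adjunction formula on the regular surface $X'$ gives
\[
\varepsilon m+\varepsilon m^2(F_Y^2-1)=-2\chi(G,\MO_G)\geq-2h^0(G,\MO_G)\geq-2\varepsilon m.
\]
Therefore $F_Y^2\geq 1-3/m\geq 1-3/p$.
\end{proof}

\section{The case when $\oX$ is not normal}\label{s-nonnormal}

In this section we use Notation \ref{n-D} and assume $p\geq 13$. We suppose that $\oX$ is not normal and derive a contradiction. Fix $F$ and $F_Y$ as in Proposition \ref{p-F2}.

\subsection{Non-reduced case}

\begin{prop}\label{p-reduced}
$\oX$ is reduced.
\end{prop}

\begin{proof}
Suppose not, and take $P$ as in Lemma \ref{l-jac}(2). Since $F_Y$ is nef, we have
\[
(p-1)P\cdot F_Y\leq(p-1)C\cdot F_Y\leq 2.
\]
As $P$ moves in a pencil, some effective divisor $P'\sim P$ passes through a point of $F_Y$ at which $Y$ is smooth. If $P'$ does not contain $F_Y$, then $P'\cdot F_Y\geq 1$. Otherwise $P'\cdot F_Y\geq F_Y^2$. By Proposition \ref{p-F2}, we obtain $(p-1)(1-3/p)\leq 2$ in both cases, which is false.
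\end{proof}

\subsection{Configuration of the non-smooth curves}

From now on $\oX$ is reduced, so that $\varepsilon=1$ and $L\neq 0$. Write $L=\Gamma_1+\cdots+\Gamma_s$ as a sum of prime divisors, and set $d_i:=h^0(\Gamma_i,\MO_{\Gamma_i})$. Each $d_i$ is a power of $p$.

\begin{lem}\label{l-num}
The following hold.
\begin{enumerate}
\item $L$ is connected and $\Supp D=\Supp L_Z$.
\item If $A$ is a divisor on $X$ with $0\leq A\leq cL$, then $A^2\leq\frac{26}{5}c^2$.
\item If $A$ is an effective nef divisor on $X$ with $A^2=0$, then $A\cdot\Gamma_i=0$ for every $i$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $\rho(\Supp D)$ is the union of $\Supp C=\Supp L_Y$ and finitely many points. It is connected by Proposition \ref{p-rational}(3), and hence equal to $\Supp L_Y$. Together with $D\geq(p-1)\rho^*C$, this implies (1).

Let us show (2). By Lemma \ref{l-jac} and Proposition \ref{p-F2},
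\[
\frac{p-1}{p}L_Z\cdot F\leq(p-1)C\cdot F_Y\leq 2.
\]
As $L_Z\cdot F$ is an integer, we get $L_Z\cdot F\leq 2$. Hence $0\leq A_Y\cdot F_Y\leq 2c$. The Hodge index theorem gives
\[
A^2\leq\frac{(A_Y\cdot F_Y)^2}{F_Y^2}\leq\frac{4c^2}{1-3/13}=\frac{26}{5}c^2.
\]

Let us show (3). Suppose that $A\cdot\Gamma_i>0$ for some $i$. Then $K_Z\cdot A_Z=-(p-1)C\cdot A_Y<0$. By the Riemann--Roch theorem, $|nA_Z|$ has a nonzero mobile part $M$ for $n\gg 0$. We have $0\leq M^2\leq nM\cdot A_Z\leq n^2A_Z^2=0$. Hence $|M|$ is base point free, and its Stein factorisation is a fibration over a curve. A general fibre $F'$ is integral \cite[Corollary 7.3]{Bad01}, and it is numerically proportional to $A_Z$ by the Hodge index theorem. Then $K_Z\cdot F'<0$, so that this fibration is a ruling. However, $F'$ is disjoint from all the $\rho$-exceptional curves, which contradicts Proposition \ref{p-rational}(1).
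\end{proof}

\begin{prop}\label{p-config}
One of the following holds.
\begin{enumerate}
\item[(A)] There is an effective divisor $A$ with $\Supp A=\Supp L$ such that $A\cdot\Gamma_i=0$ for every $i$ and some $\Gamma_i$ has coefficient one in $A$.
\item[(B)] The numbers $d_i$ have a common value $d\geq p$, each $\Gamma_i$ is a projective line over $H^0(\Gamma_i,\MO_{\Gamma_i})$, and $(-\Gamma_i\cdot\Gamma_j/d)_{i,j}$ is the Cartan matrix of a Dynkin diagram of type $A$, $D$, or $E$.
\end{enumerate}
\end{prop}

\setcounter{step}{0}
\begin{proof}
We proceed in three steps.

\begin{step}\label{s1}
$\Gamma_i^2\leq 0$ for every $i$.
\end{step}

Suppose that $\Gamma:=\Gamma_i$ satisfies $\Gamma^2>0$. Then $\Gamma_Z$ is effective, nef, and big. Such a divisor is numerically connected by the Hodge index theorem, and hence $h^0(\Gamma_Z,\MO_{\Gamma_Z})=1$ by Ramanujam's lemma. It follows that
\[
\Gamma^2-(p-1)C\cdot\Gamma_Y=\Gamma_Z\cdot(\Gamma_Z+K_Z)\geq-2.
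\]
Here $C\cdot\Gamma_Y$ is a positive integer, because $\Gamma_Y$ is nef and Cartier, $\Gamma_Y^2>0$, and $C$ contains $\Supp\Gamma_Y$. Thus $\Gamma^2\geq p-3\geq 10$, which contradicts Lemma \ref{l-num}(2).

\medskip

If $\Gamma_i^2=0$ for some $i$, then $L=\Gamma_i$ by (1) and (3) of Lemma \ref{l-num}, and (A) holds. We may thus assume that $\Gamma_i^2<0$ for every $i$.

\begin{step}\label{s2}
Each $\Gamma_i$ is a projective line over $k_i:=H^0(\Gamma_i,\MO_{\Gamma_i})$. The numbers $d_i$ have a common value $d\geq p$. Moreover, $\Gamma_i^2=-2d$, and $\Gamma_i\cdot\Gamma_j\in\{0,d,2d\}$ for $i\neq j$.
\end{step}

By adjunction, $\omega_{\Gamma_i}^{-1}$ is ample. Hence $\Gamma_i$ is a conic over $k_i$ \cite[Lemma 10.6]{Kol13}. As $k_i$ is separably closed of odd characteristic, we get $\Gamma_i\simeq\P^1_{k_i}$ and $\Gamma_i^2=-2d_i$. If $d_i=1$, then $\Gamma_i$ would be a smooth Cartier divisor and $X$ would be smooth along it. Hence $d_i\geq p$.

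Assume that $\Gamma_i$ and $\Gamma_j$ are distinct and meet. Then $\Gamma_i\cdot\Gamma_j$ is a positive multiple of $d_j$. If $d_i<d_j$, then $d_j\geq pd_i$ and
\[
(2\Gamma_i+\Gamma_j)^2\geq-8d_i+4d_j-2d_j\geq(2p-8)p,
\]
which contradicts Lemma \ref{l-num}(2). Since $L$ is connected, all the $d_i$ are equal. If $\Gamma_i\cdot\Gamma_j\geq 3d$, then $(\Gamma_i+\Gamma_j)^2\geq 2d\geq 26$, which again contradicts Lemma \ref{l-num}(2).

\begin{step}\label{s3}
Either {\rm (A)} or {\rm (B)} holds.
\end{step}

Join $\Gamma_i$ and $\Gamma_j$ by $\Gamma_i\cdot\Gamma_j/d$ edges. The resulting graph is connected, and any two vertices are joined by at most two edges. If it is a Dynkin diagram of type $A$, $D$, or $E$, then (B) holds. Otherwise it contains an extended Dynkin diagram as an induced subgraph. Let $A$ be the primitive positive null vector of this subgraph. Then $A$ is nef, $A^2=0$, and $A$ has a coefficient equal to one. By Lemma \ref{l-num}(3), we have $A\cdot\Gamma_i=0$ for every $i$. As $L$ is connected, we get $\Supp A=\Supp L$. Thus (A) holds.
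\end{proof}

\subsection{Exclusion of the two configurations}

\begin{prop}\label{p-notA}
The case {\rm (A)} does not occur.
\end{prop}

\begin{proof}
Suppose that (A) holds, and let $\Gamma$ be a component with coefficient one in $A$. Let $\Theta\subset Z$ be the proper transform of $\Supp\Gamma_Y$. Let $\gamma$ and $\delta$ be the coefficients of $\Theta$ in $A_Z$ and $D$, respectively. We first show that
\begin{equation}\label{e-lower}
\delta\geq p-1\qquad\text{and}\qquad\delta\geq\frac{p-1}{p}\gamma.
\end{equation}
The first inequality follows from $\rho_*D=(p-1)C$. By Zariski's lemma, the intersection form on the components of $L_Y$ is negative semi-definite, and its radical is spanned by $A_Y\not\equiv 0$. Hence these components are numerically independent. Both sides of the equivalence in Lemma \ref{l-jac} are supported on $L_Y$, and so they are equal as $\Q$-divisors. This gives the second inequality.

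Let $\sigma:Z\to Z_0$ be obtained by successively contracting $(-1)$-curves in the support of $A_Z$ and of its images, until none is left. Set $A_0:=\sigma_*A_Z$ and $D_0:=\sigma_*D\in|-K_{Z_0}|$. As $A_Z$ has degree zero on each of its components, we have
\[
A_Z=\sigma^*A_0,\qquad K_Z+D=\sigma^*(K_{Z_0}+D_0).
\]
By Lemma \ref{l-num}(1), the divisors $A_0$ and $D_0$ have the same connected support. In particular, $K_{Z_0}\cdot A_0=-D_0\cdot A_0=0$. If $A_0$ is reducible, then each of its components has negative self-intersection number and is not a $(-1)$-curve, so that $K_{Z_0}$ has non-negative degree on it. Hence, whether or not $A_0$ is reducible, $K_{Z_0}$ and $D_0$ have degree zero on every component of $A_0$.

It follows that $K_{Z_0}^2=0$. The rational surface $Z_0$ thus contains a $(-1)$-curve, on which $D_0$ has degree one. Hence the coefficients of $D_0$ have no common divisor. Therefore $D_0$ is an indecomposable curve of canonical type, and $A_0=jD_0$ for an integer $j\geq 1$.

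Such a curve belongs to Kodaira's list (see \cite[Chapter III, \S 1]{CD89}). The log canonical thresholds of the curves in this list are as follows:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c|c|c|c}
{\rm I}_n&{\rm II}&{\rm III}&{\rm IV}&{\rm I}_n^*&{\rm IV}^*&{\rm III}^*&{\rm II}^*\\ \hline
1&5/6&3/4&2/3&1/2&1/3&1/4&1/6
\end{array}
\]
Hence $(Z_0,\frac16D_0)$ is log canonical. Let $w=\gamma/j$ be the coefficient of $\Theta$ in $\sigma^*D_0$, and let $b$ be its coefficient in $K_Z-\sigma^*K_{Z_0}$. Then $b+1\geq w/6$ and $\delta=w-b$. By (\ref{e-lower}), we obtain
\[
\delta\leq\frac56w+1\leq\frac56\gamma+1\leq\frac{5p}{6(p-1)}\delta+1.
\]
This means $(p-6)\delta\leq 6(p-1)$. Since $\delta\geq p-1$, we get $p\leq 12$, which is a contradiction.
\end{proof}

\begin{prop}\label{p-notB}
The case {\rm (B)} does not occur.
\end{prop}

\setcounter{step}{0}
\begin{proof}
Suppose that (B) holds. Let $A$ be the divisor corresponding to the highest root, so that $\Supp A=\Supp L$ and $A\cdot\Gamma_i\leq 0$ for every $i$. Set $\Gamma:=\Gamma_1$ and $k':=H^0(\Gamma,\MO_\Gamma)$.

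\begin{step}\label{sB1}
The restriction map $H^0(A,\MO_A)\to k'$ is an isomorphism.
\end{step}

The highest root is reached from $\Gamma$ by repeatedly replacing a root $A'$ by $A'+\Gamma_i$, where $A'\cdot\Gamma_i=d$. The kernel of $\MO_{A'+\Gamma_i}\to\MO_{A'}$ is then the sheaf $\MO(-1)$ on the projective line $\Gamma_i$. This sheaf has no cohomology, and the assertion follows.

\begin{step}\label{sB2}
$D\leq A_Z$.
\end{step}

Let $D_1$ be the coefficientwise minimum of $D$ and $A_Z$, and set $D_2:=D-D_1$. Then $D_1\neq 0$. The effective divisors $A_Z-D_1$ and $D_2$ have no common component, and $A_Z$ has non-positive degree on every component of $D$. Hence
\[
D_1\cdot D_2=A_Z\cdot D_2-(A_Z-D_1)\cdot D_2\leq 0.
\]
By Proposition \ref{p-rational}(4), we get $D_2=0$.

\begin{step}\label{sB3}
The coefficient $\delta$ of $\Supp\Gamma_Y$ in the conductor $(p-1)C$ is at most two.
\end{step}

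By Steps \ref{sB1} and \ref{sB2} and Proposition \ref{p-rational}(3), we have a morphism $D\to A\times_k\ok$ which induces
\[
k'\otimes_k\ok=H^0(A\times_k\ok,\MO)\longrightarrow H^0(D,\MO_D)=\ok.
\]
Hence the nilradical $\mathfrak r$ of $k'\otimes_k\ok$ maps to zero in $\MO_D$.

Let $R$ be the local ring of $\oX$ at the point over the generic point of $\Gamma$. Its normalisation $R^\nu$ is a discrete valuation ring, and the conductor $\mathfrak c$ consists of the elements of $R^\nu$ of order at least $\delta$. Let $\varpi\in\MO_{X,\Gamma}$ be a uniformiser, let $\gamma$ be its order in $R^\nu$, and let $f$ be the degree of the residue field extension of $R\subset R^\nu$. Since $R/\varpi R=k'(u)\otimes_k\ok$, we have
\[
f\gamma=\length_R(R^\nu/\varpi R^\nu)=\length_R(R/\varpi R)=d.
\]

The ring $R/\mathfrak c$ is a quotient of the local ring of $A\times_k\ok$ at our point, and it is a subring of the local ring $R^\nu/\mathfrak c$ of $D$. The maximal ideal of the former local ring is generated by $\varpi$ and $\mathfrak r$. Hence the maximal ideal of $R/\mathfrak c$ is generated by $\varpi$. For $n:=\length(R/\mathfrak c)$, we thus have $\varpi^{n-1}\notin\mathfrak c$, i.e., $(n-1)\gamma<\delta$. As $R$ is Gorenstein, we also have $f\delta=\length_R(R^\nu/\mathfrak c)=2n$. Therefore
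\[
(n-1)d=(n-1)f\gamma<f\delta=2n.
\]
By $d\geq 13$, we get $n=1$, and hence $\delta\leq 2$.

\medskip

Step \ref{sB3} contradicts $\delta\geq p-1$.
\end{proof}

Propositions \ref{p-reduced}, \ref{p-config}, \ref{p-notA}, and \ref{p-notB} together prove the following.

\begin{thm}\label{t-normal}
We use Notation \ref{n-main}. If $p\geq 13$, then $\oX$ is normal.
\end{thm}

\section{The case when $\oX$ is normal}\label{s-normal}

\subsection{Isolated non-smooth points}

The integral closure of an ideal $\mathfrak a$ is denoted by $\overline{\mathfrak a}$. The argument for the following lemma is due to Lipman--Teissier \cite{LT81}.

\begin{lem}\label{l-LT}
Let $(R,\n)$ be the local ring of a normal Gorenstein surface over $\ok$ at a closed point. Assume that $\n\,\omega_R\subset H^0(W,\omega_W)$ for a resolution $W\to\Spec R$. Then $\n\cdot\overline{\q^2}\subset\q$ for every ideal $\q$ generated by a system of parameters.
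\end{lem}

\begin{proof}
The module $H^0(W,\omega_W)$ does not depend on $W$, and so we may assume that $\q\MO_W$ is invertible. The two generators of $\q$ give an exact Koszul complex
\[
0\to\omega_W\to(\q\,\omega_W)^{\oplus 2}\to\q^2\omega_W\to 0.
\]
We have $H^1(W,\omega_W)=0$ \cite[Theorem 10.4]{Kol13}. Therefore
\[
\n\cdot\overline{\q^2}\cdot\omega_R\subset H^0(W,\q^2\omega_W)=\q\,H^0(W,\q\,\omega_W)\subset\q\,\omega_R.
\]
The assertion follows from $\omega_R\simeq R$.
\end{proof}

\begin{prop}\label{p-local}
We use Notation \ref{n-main}. Assume $p\geq 13$. Let $x\in X$ be a closed point at which $X$ is not smooth, with residue field $k'$, and set $q:=[k':k]$. Assume that the local ring of $\oX$ at the point over $x$ satisfies the hypothesis of Lemma \ref{l-LT}. Then this point is a rational double point of type $A_{q-1}$.
\end{prop}

\setcounter{step}{0}
\begin{proof}
Let $\m$ be the maximal ideal of $\MO_{X,x}$, and let $(R,\n)$ be the completion of $\MO_{X,x}\otimes_k\ok$. The conclusion of Lemma \ref{l-LT} only involves $\n$-primary ideals, and hence it holds for $R$. Set
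\[
\Lambda:=R/\m R=k'\otimes_k\ok.
\]
Choose a $p$-basis $s_1,\dots,s_r$ of $k'$ over $kk'^p$, and let $z_i\in R$ be a lift of $s_i\otimes 1-1\otimes s_i\in\Lambda$. The images of $z_1,\dots,z_r$ minimally generate the maximal ideal of $\Lambda$, and $\Lambda$ surjects onto
\[
k'\otimes_{kk'^p}\ok=\ok[z_1,\dots,z_r]/(z_1^p,\dots,z_r^p).
\]
Choose $w_1,\dots,w_a\in\m R$ such that $w_1,\dots,w_a,z_1,\dots,z_r$ minimally generate $\n$. Then $a\leq 2$. As $X$ is regular, $R$ is a complete intersection, and so
\[
R=S/(f_1,\dots,f_c),\qquad S:=\ok[[w_1,\dots,w_a,z_1,\dots,z_r]],\qquad a+r=c+2,\quad c\geq 1.
\]
The inverse image $I\subset S$ of $\m R$ is contained in $(w_1,\dots,w_a,z_1^p,\dots,z_r^p)$.

\begin{step}\label{sL1}
Each $f_j$ and all its first partial derivatives lie in $I$. In particular,
\[
f_j\in(w_1,\dots,w_a)^2+(z_1^p,\dots,z_r^p).
\]
\end{step}

Clearly $f_j\in I$. The module $\Omega_{\oX/\ok}\otimes\Lambda$ is obtained from the $k'$-vector space $\Omega_{X/k}\otimes k'$ by scalar extension. Hence it is free over $\Lambda$, and its rank is the embedding dimension $a+r$. On the other hand, it is the cokernel of the Jacobian matrix $\Lambda^c\to\Lambda^{a+r}$. This matrix is therefore zero. The last assertion follows by expanding $f_j$ in powers of $w_1,\dots,w_a$.

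\begin{step}\label{sL2}
$(c,a,r)=(1,2,1)$.
\end{step}

Suppose not. Give each $w_i$ the weight $1/2$ and each $z_i$ the weight $1/p$. The weight of a power series is the least weight of its monomials. By Step \ref{sL1}, each $f_j$ has weight at least one. Set $\mathfrak a:=(w_1^2,\dots,w_a^2,z_1^p,\dots,z_r^p)$, and let $h_1$ and $h_2$ be general $\ok$-linear combinations of these generators. Then $\q:=(h_1,h_2)R$ is a reduction of $\mathfrak aR$. By the valuative criterion, every monomial of weight at least two belongs to $\overline{\q^2}$.

Write each of $f_1,\dots,f_c,h_1,h_2$ as an $S$-linear combination of the variables, in such a way that the coefficient of a variable of weight $\lambda$ has weight at least $1-\lambda$. Let $\Delta$ be the determinant of the resulting square matrix. Since $f_1,\dots,f_c,h_1,h_2$ is a regular sequence, $\Delta$ generates the socle of $R/\q$ \cite[Corollary 2.3.10]{BH93}. In particular, $\Delta\notin\q$. The weight of $\Delta$ is at least $2+\sigma$, where
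\[
\sigma:=c-\frac a2-\frac rp.
\]
If $c\geq 2$, then $\sigma\geq c-1-c/p\geq 1/p$. If $c=1$ and $a\leq 1$, then $\sigma\geq 1/2-2/p\geq 1/p$. Hence each monomial of $\Delta$ has weight at least $2+1/p$. Such a monomial either is divisible by some $z_i$ or has degree at least five in $w_1,\dots,w_a$. In both cases it is the product of a variable and a monomial of weight at least two. Thus $\Delta\in\n\cdot\overline{\q^2}\subset\q$, which is a contradiction.

\begin{step}\label{sL3}
$R$ is of type $A_{q-1}$.
\end{step}

Let $\mathfrak j\subset\m$ be the Jacobian ideal, i.e., the second Fitting ideal of $\Omega_{X/k}$ at $x$. Choose generators $u,v$ of $\m$ such that either $\mathfrak j=\m$ or $\mathfrak j\subset(u)+\m^2$. By Step \ref{sL2}, we may take $(w_1,w_2)=(u,v)$. Writing $z:=z_1$, we have $\Lambda=\ok[z]/(z^q)$ and $I=(u,v,z^q)=(u,v,f_1)$. By Step \ref{sL1}, after multiplying $f_1$ by a unit, we obtain
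\[
f_1=z^q-g,\qquad g=\alpha u^2+\beta uv+\gamma v^2,\qquad\alpha,\beta,\gamma\in S.
\]
The $\Lambda$-module $\m R/\m^2R$ is free with basis $u,v$. The image of $\mathfrak jR$ in it is generated by $2\alpha u+\beta v$ and $\beta u+2\gamma v$.

If $\mathfrak j=\m$, then $\beta^2-4\alpha\gamma$ is a unit. By Hensel's lemma, $g=u'v'$ for coordinates $u',v',z$ of $S$. Hence $R$ is of type $A_{q-1}$.

Suppose that $\mathfrak j\subset(u)+\m^2$. Then $\beta,\gamma\in\m R$, and so $z^q\in u^2R+\m^3R$. Set $\q:=(u^2,v^3)R$. Let $\nu$ be a real valuation which is non-negative on $R$ and satisfies $\nu(\q)=1$. Then $\nu(u)\geq 1/2$, $\nu(v)\geq 1/3$, and $\nu(z)\geq 1/q$. By $q\geq 13$, we get
\[
\nu(uv^2z^{q-2})\geq\frac12+\frac23+1-\frac2q\geq 2.
\]
Hence $uv^2z^{q-2}\in\overline{\q^2}$, and Lemma \ref{l-LT} gives $uv^2z^{q-1}\in\q$. However, $uv^2$ generates a submodule of $\MO_{X,x}/(u^2,v^3)$ isomorphic to $k'$. It thus generates a submodule of $R/\q$ isomorphic to $\Lambda$, in which $z^{q-1}\neq 0$. This is a contradiction.
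\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{t-main}
Let $X$ be a regular $K$-trivial surface over a field $k$ of characteristic $p\geq 13$. Assume that $X$ is not smooth. Then $p\leq 19$, and $X\times_k\ok$ is a normal surface with exactly one singular point. This point is of type $A_{p-1}$, and the minimal resolution is a K3 surface.
\end{thm}

\begin{proof}
By Remark \ref{r-reduction}, we may use Notation \ref{n-D}. By Theorem \ref{t-normal}, we have $Y=\oX$ and $C=0$. Hence $D$ is $\rho$-exceptional and $\omega_Z=\rho^*\omega_Y(-D)$.

We check the hypothesis of Lemma \ref{l-LT} at a closed point $y\in Y$. It is clear unless $y\in\rho(\Supp D)$. In that case $H^0(D,\MO_D)=\ok$ by Proposition \ref{p-rational}(3). Hence all of $D$ lies over $y$, and every element of $\m_y$ restricts to zero on $D$. This means that $\m_y\omega_Y\subset\rho_*\omega_Z$ around $y$, as required.

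By Proposition \ref{p-local}, the singular points of $Y$ are of types $A_{q_1-1},\dots,A_{q_n-1}$, where $n\geq 1$ and each $q_i>1$ is a power of $p$. In particular, $K_Z\equiv 0$. By \cite{BM77}, either $Z$ is a K3 surface and $b_2(Z)=22$, or $b_2(Z)\leq 10$. The exceptional curves and the pullback of an ample divisor are numerically independent, and hence
\[
13\leq 1+\sum_{i=1}^n(q_i-1)\leq b_2(Z)\leq 22.
\]
Therefore $Z$ is a K3 surface, $n=1$, and $q_1=p\leq 19$.
\end{proof}

\begin{cor}\label{c-fib}
Let $f:\mathcal X\to B$ be as in Corollary \ref{i-fib}. If $\mathcal X$ is canonical and $p\geq 13$, then a general fibre is a canonical surface. If $\mathcal X$ is terminal and $p\geq 23$, then a general fibre is smooth.
\end{cor}

\begin{proof}
Let $V$ be the generic fibre, defined over $k:=K(B)$, and let $\mu:X\to V$ be its minimal resolution. By \cite[Theorem 2.29]{Kol13}, the morphism $\mu$ is crepant if $\mathcal X$ is canonical, and it is an isomorphism if $\mathcal X$ is terminal. Thus $X$ is a regular $K$-trivial surface. By Theorem \ref{t-main}, $X\times_k\ok$ is a canonical surface, and it is smooth if $p\geq 23$. The equalities $\mu_*\MO_X=\MO_V$ and $K_X=\mu^*K_V$ persist over $\ok$, so that $V\times_k\ok$ is a canonical surface as well. Both assertions follow by spreading out.
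\end{proof}

\section{Examples}\label{s-ex}

In this section we prove Theorem \ref{i-ex}. Set $k:=\F_p(t)$.

\subsection{Non-smooth surfaces}

For $p\geq 11$, the equations below are twisted forms of those of Kond\=o's K3 surfaces with an automorphism of order $p$ \cite{Kon92}. For $\mu_p$-actions on K3 surfaces with rational double points, see Matsumoto \cite{Mat23}.

\begin{prop}\label{p-ex1}
If $p\leq 19$, then there is a regular $K$-trivial surface $X$ over $k$ with $K_X\sim 0$ which is not smooth.
\end{prop}

\begin{proof}
For $p\leq 3$, take the product of an elliptic curve and the regular plane cubic $y^2=x^3+t$. Assume $p\geq 5$, and define $(a,b)$ by the following table, so that $3a-2b=p$:
\[
\begin{array}{c|cccccc}
p&5&7&11&13&17&19\\ \hline
(a,b)&(5,5)&(5,4)&(5,2)&(5,1)&(7,2)&(7,1)
\end{array}
\]
Let $W\to\P^1_k$ be the Weierstrass surface
\[
y^2=x^3+z^ax+tz^b,
\]
whose coefficients are regarded as sections of $\MO_{\P^1}(8)$ and $\MO_{\P^1}(12)$. Then $K_W\sim 0$. Over $z\neq 0,\infty$, the equation can be solved for $t$, and hence $W$ is regular there. The equation is minimal at $z=0$ and $z=\infty$, because $b<6$ and $8-a<4$. Therefore the minimal resolution $X\to W$ is crepant \cite[Theorem 9.4.35]{Liu02}, and $K_X\sim 0$.

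The discriminant is a constant multiple of $z^{2b}(4z^p+27t^2)$. Over $\ok$, it has a zero of order $p$ at a point where $z^a\neq 0$. Hence $X\times_k\ok$ has a singular point of type $A_{p-1}$.
\end{proof}

\subsection{Characteristic eleven}

The next surface is a twist of a rational elliptic surface by an $\alpha_{11}$-torsor. Twisting by infinitesimal group schemes is a standard source of regular non-smooth varieties (cf.\ \cite{BM76}, \cite{WZ}).

\begin{prop}\label{p-ex2}
Assume $p=11$. Then the affine surface
\[
V:=\{\zeta^{11}+4u^4v+6uv^3=t\}\subset\A^3_k
\]
is birational to a regular $K$-trivial surface $X$ with $K_X\sim 0$ which is geometrically integral but not geometrically normal.
\end{prop}

\setcounter{step}{0}
\begin{proof}
The surface $V$ is a localisation of $\Spec\F_{11}[\zeta,u,v]$, and hence it is regular. For $g:=4u^4v+6uv^3$, we have
\[
g_u=6v(v^2-u^3),\qquad g_v=7u(v^2-u^3).
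\]
Hence $V$ is not smooth along the prime divisor $\Gamma:=\{v^2=u^3\}$. The curve $\Gamma$ is not regular at the point $u=v=0$. The dualising sheaf of $V$ is generated by $\omega:=d\zeta\wedge du/g_v$. Set $w:=(v^2-u^3)^{-1}\in K(V)$.

\begin{step}\label{sE1}
There is a smooth geometrically integral surface $U'$ over $k$, birational to $V$, on which $\omega$ has no zeros or poles and $w$ defines a proper morphism $U'\to\A^1_k$. Its fibres are irreducible, and its generic fibre is a smooth curve of genus one.
\end{step}

Let $U\to\A^1$ be the Weierstrass fibration $y^2=x^3+w$ over $\F_{11}$. The surface $U$ is smooth, and $\eta:=dx\wedge dy=dx\wedge dw/2y$ has no zeros or poles on it. The derivation $H:=2y\,\partial_x+3x^2\partial_y$ satisfies $d\varphi\wedge dw=H(\varphi)\eta$ for every function $\varphi$. Hence $H$ is regular on $U$ and $H(w)=0$. Set
\[
z:=\frac{4x^4y+6xy^3}{w^2},\qquad u:=\frac{x^{11}}{w^4},\qquad v:=\frac{y^{11}}{w^6}.
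\]
In characteristic eleven we have
\[
H(4x^4y+6xy^3)=12x^6+86x^3y^2+12y^4=(y^2-x^3)^2,
\]
and therefore
\[
H(z)=1,\qquad z^{11}=g(u,v),\qquad v^2-u^3=w^{-1}.
\]
In particular, $dz\wedge dw=\eta$, so that $z,w$ is a $p$-basis of $K(U)$. It follows that $H^{11}=0$ and $K(U)=\F_{11}(z,u,v)$.

Set $k':=k(\tau)$, where $\tau^{11}=t$. The $k$-linear derivation $\partial:=H+\partial_\tau$ on $U\times_{\F_{11}}k'$ satisfies $\partial^{11}=0$ and $\partial(\tau)=1$. By inseparable descent, the quotient $U'$ by $\partial$ is a $k$-scheme with $U'\times_kk'\simeq U\times_{\F_{11}}k'$. Hence $U'$ is smooth, and $w:U'\to\A^1_k$ has the required properties. The functions $\zeta:=\tau-z$, $u$, and $v$ are annihilated by $\partial$. They generate $k'(x,y)$ over $k'$, and so they generate $K(U')$ over $k$. As $\zeta^{11}+g(u,v)=t$, we get $K(U')=K(V)$. Finally, $du=7u\,dw/w$ and $g_v=7u/w$ give
\[
\omega=-dz\wedge dw=-\eta
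\]
over $k'$. Thus $\omega$ has no zeros or poles on $U'$.

\begin{step}\label{sE2}
Let $X\to\P^1_k$ be the minimal regular model of the generic fibre of $U'\to\A^1_k$. Then $K_X\sim 0$ and $X$ is not geometrically normal.
\end{step}

By Step \ref{sE1}, the surface $X$ is geometrically integral and agrees with $U'$ over $\A^1_k$. Hence ${\rm div}(\omega)$ is supported on the fibre $X_\infty$. By minimality, $K_X$ has non-negative degree on each component of $X_\infty$. Since $K_X\cdot X_\infty=0$, all these degrees vanish. By Zariski's lemma, ${\rm div}(\omega)=\lambda X_\infty$ for some $\lambda\in\Q$.

Choose a regular projective compactification $X'$ of $V$ on which $w$ defines a morphism to $\P^1_k$. By minimality, we have a birational morphism $X'\to X$ \cite[Theorem 9.3.21]{Liu02}. It is a composition of blowups at closed points, and so its exceptional curves are regular. Hence it does not contract the closure of $\Gamma$. Thus $X$ and $V$ are isomorphic around the generic point of $\Gamma$, and $\Gamma$ gives a component of $X_\infty$. As $\omega$ has order zero along $\Gamma$, we get $\lambda=0$, i.e., $K_X\sim 0$. Since $X$ is not smooth along a divisor, it is not geometrically normal.
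\end{proof}

\begin{ex}
Case (III) also occurs when $p=11$. The Weierstrass surface $y^2=x^3+z^{11}+t$ over $\P^1_k$, with $z^{11}+t$ regarded as a section of $\MO_{\P^1}(12)$, is regular and has trivial canonical divisor. Over $\ok$, it has a unique singular point, which is isomorphic to $y^2=x^3+z^{11}$ and is not a rational double point.
\end{ex}

\end{document}
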